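# Layered Convex Hulls

Claude

*Autonomous unpublished manuscript*

## Abstract

A dynamic convex hull is *explicit* if its edges are kept, in order, in a search tree. In 1981, Overmars and van Leeuwen showed how to maintain such a tree in $O(\log^2 n)$ time per insertion or deletion. Later structures reach $O(\log n)$ amortized time by representing the hull implicitly. They answer extreme-point and tangent queries, but do not maintain the area, the perimeter, or the number of vertices. For those tasks the 1981 bound has not been improved, even with amortization.

We give a deterministic, linear-space structure that maintains an explicit planar hull in $O(\log n)$ amortized time per update. This is optimal on the algebraic real RAM. The construction resembles layered list labeling: each layer embeds the hull of all older points as a short list of opaque arcs, and presents its own hull to the next layer in the same form.

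## 1 Introduction

The **dynamic convex hull problem** asks us to track the convex hull of a planar point set under insertions and deletions. One update can change almost every edge, so we cannot afford to list the changes. The strongest practical substitute is to keep the whole hull in a search tree.

**Definition 1.** Give each edge a weight from a fixed monoid, computable in constant time from its endpoints. A data structure maintains the hull of $n$ points **explicitly** if, after every update, it provides a tree for the upper hull and a tree for the lower hull such that:

- the leaves are the edges, in order, and the height is $O(\log n)$;
- each internal node has at least two and at most $O(1)$ children;
- each node stores the first edge, the last edge, and the total weight of its subtree.

Such trees support binary search on the hull. With suitable weights, their roots also give its area, perimeter, and number of vertices.

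**$O(\log^2 n)$ updates and the state of the art.** Overmars and van Leeuwen [14] maintain an explicit hull in $O(\log^2 n)$ worst-case time per update. Faster structures have been found in three directions.

1. **Restricted updates.** Logarithmic time is possible with insertions only [15], and in the amortized sense with deletions only [8] or offline [9]. Constant time is possible for updates at the ends of a simple path [3].

2. **Implicit hulls.** Chan [6] obtained $O(\log^{1+\varepsilon} n)$ amortized updates by giving up the tree. This was improved to $O(\log n\log\log n)$ [4, 12], and then by Brodal and Jacob to $O(\log n)$ [5]. These structures answer extreme-point, tangent, and neighbor queries in $O(\log n)$ time.

3. **Harder queries on implicit hulls.** For intersecting the hull with a line, Chan obtained query and amortized update time $O(\log^{3/2} n)$ [6]. He later improved this, using randomization, to $2^{O(\sqrt{\log\log n\,\log\log\log n})}\log n$ [7].

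None of these maintains an explicit hull under general online updates. As van der Hoog, Reinstädtler, and Rotenberg noted in 2026 [16], the structure of [14] is still the best known for that problem. Must explicitness cost an extra logarithmic factor? We show that it need not.

The fast implicit structures use the logarithmic method [2]. They divide the points by age into batches and combine the batches' answers at query time. This does not work for area, since the area of the hull of a union is not determined by the areas for its parts.

Bender, Conway, Farach-Colton, Komlós, and Kuszmaul [1] faced a similar failure of side-by-side composition in list labeling. Their remedy was to *embed* one structure in another. The inner structure catches up at checkpoints. The outer one buffers newer insertions and treats the inner one's slots as opaque items. The result offers the same interface as its parts, so it can be embedded again. Our layers nest in a similar way.

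Our first result concerns a single layer. A **chain** is the vertex sequence of an upper hull. A **replacement** substitutes a possibly empty list for one vertex, so that the result is a chain lying on or below the previous one.

**Theorem 2.** *Let $P$ and $Y$ be chains, and let $Q$ be the upper hull of their union. Suppose that the end vertices of $P$ are the end vertices of $Q$ and are never replaced. Then $Q$ can be maintained under replacements of any other vertex of $P$, and of any vertex of $Y$ that lies on $Q$. If $m$ vertices ever belong to $P$ or $Y$, and $d$ replacements occur in $Y$, the total time is $O(m+d\log m)$ and the space is $O(m)$.*

Stacking $O(\log n)$ layers gives the main result.

**Theorem 3.** *There is a deterministic data structure that explicitly maintains the convex hull of $n$ points in the plane, using $O(n)$ space and $O(\log n)$ amortized time per insertion or deletion.*

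The bound is optimal on the algebraic real RAM, where insertions need $\Omega(\log n)$ amortized time whenever extreme-point queries take $O(n^{1-\varepsilon})$ time [5]. Our update bound is amortized, whereas that of [14] is worst-case.

**Technical overview.** Layer $i$ lives for $2^i$ steps. It maintains the hull of all points inserted up to its checkpoint, and later insertions go to younger layers. Its hull therefore only shrinks during its life.

That hull may have far more than $2^i$ edges. The layer sees the older points' hull as just $O(2^i)$ *arcs*, each represented by the triangle between its chord and its two end lines. It merges these triangles with its own batch, and it *opens* an arc only when it must look inside. There are three obstacles.

- **The hidden-vertex problem.** Brodal and Jacob [5] merge two shrinking chains in constant amortized time per change, provided that only vertices on the merged hull are replaced. We must also change the older chain where it is hidden. A binary search for each such change would cost $O(\log n)$ in every layer.

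- **The sliver problem.** A point of the batch may lie inside a triangle but above its arc. Merging with the triangle would overlook it.

- **The blow-up problem.** Opening an arc may require opening arcs in many older layers. With $\log n$ layers, we cannot lose even a constant factor per layer.

For the first problem, we run the merger of [5] on an auxiliary chain that may lag behind the true one in hidden places. We also exploit an asymmetry: a deleted point belongs to just one batch, so that one layer can spend $O(\log n)$ time on it.

For the second, we open every arc whose $x$-range contains a point of the batch. Nested sorted lists, a form of dynamic fractional cascading [13], detect such arcs in constant amortized time.

For the third, we count openings directly against the updates, regardless of which layer requested them. An opened edge is either destroyed by a deletion or remains tied to a recent point. Each update accounts for only $O(1)$ such edges in a given layer.

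## 2 Preliminaries

We work on the algebraic real RAM. The points ever inserted are assumed to be generic, meaning that they satisfy no nontrivial algebraic relation of bounded degree. Symbolic perturbation can enforce this. In Theorem 2, we assume correspondingly that no line contains a vertex of $Y$ and two other vertices of $P\cup Y$, and that the two chains share no $x$-coordinate.

We treat only the upper hull, since the lower hull is symmetric. We add two permanent **sentinels** $(\pm\omega,-\omega^2)$, where $\omega$ is symbolically large. This adds one edge at each end of the hull.

A vertex $p$ of a chain is **extreme** for slope $\sigma$ if it maximizes $y(p)-\sigma x(p)$. The slopes for which $p$ is extreme form an interval, its **cone**. One chain **covers** another if the second lies on or below the first. We use two elementary facts about replacements.

- Replacing $r$ by a list $L$ changes the extreme vertex only for slopes in the cone of $r$. For those slopes, the new extreme vertex is in $L$ or is a neighbor of $r$.
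- A vertex of the upper hull of two shrinking chains remains a vertex until it is itself replaced.

We use three published tools. The first two are the Merger and Join-Delete theorems in the full version of [5], which also treats degenerate input.

**(T1) Merger.** The upper hull of two chains can be set up in linear amortized time and maintained in linear space. A vertex $r$ of either chain may be replaced by a list $L$, *provided that $r$ is a vertex of the merged hull*. The operation returns the list $L'$ replacing $r$ on the merged hull, in amortized time $O(1+|L|+|L'|)$.

**(T2) Join-Delete.** A collection of point sets can be maintained in space linear in the number of points created. Creating a singleton takes $O(1)$ time. Joining $S_1$ and $S_2$ takes amortized time $O(|S_1|+|S_2|)$ and returns the upper hull of the union. Deleting a hull vertex returns the list $L$ that replaces it, in amortized time $O(1+|L|)$.

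**(T3) Finger trees** [10, 11]. A sorted list can be represented, after linear preprocessing, so that updates at a known position take $O(1)$ amortized time and searches within distance $k$ of a given item take $O(\log(2+k))$ time. In a list undergoing insertions and splits, splitting into parts of sizes $k_1,k_2$ takes amortized time $O(\log(2+\min(k_1,k_2)))$. This includes finding the split position from a key, or reaching the nearer end from a given item.

## 3 Embedded Hulls

We describe a structure that runs for fewer than $2^T$ steps, called **ticks**. Global rebuilding will remove this restriction.

As in [5], deleting a point initially just **marks** it, and its **removal** may happen later. A point is *present* from its insertion until its removal. Each insertion and each removal is followed by one tick.

**Batches and layers.** There are layers $0,\dots,T-1$, with larger indices being older. Layer $i$ owns a batch $B_i$ of present points, stored in (T2) and in a list sorted by $x$. Initially all batches are empty.

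At tick $t$, let $2^k$ be the largest power of two dividing $t$. We join $B_0,\dots,B_{k-1}$ and the newly inserted point, if any, to form $B_k$. The smaller batches become empty. We then create layers $k,k-1,\dots,0$ afresh, in that order.

Thus $|B_i|\le 2^i$, and a **life** of layer $i$ contains at most $2^i$ ticks. Let $H_i$ be the upper hull of the sentinels and $B_i\cup\dots\cup B_{T-1}$. During one life of layer $i$, this hull changes only through removals.

**Links and outlines.** A **link** is a nonempty run of consecutive hull edges. It is an **arc** if it has more than one edge. Each link records its first edge, last edge, and total weight. A list of links **describes** a hull if their concatenation is that hull. The endpoints of its links are its **joints**.

The **apex** of an arc is the intersection of the lines through its first and last edges. The **outline** of a list is the chain formed by its joints and apexes. It covers the hull described by the list.

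Dividing an arc into smaller links changes the outline by a replacement of that arc's apex. For an arc of two edges, the apex is already the middle vertex, and this replacement is only a renaming.

**The state of a layer.** Layer $i$ outputs a list $O_i$ describing $H_i$. Its input is $O_{i+1}$, where $O_T$ is the single edge between the sentinels.

Let $P_i$ be the outline of $O_{i+1}$, and let $Y_i$ be the upper hull of $B_i$. The layer uses Theorem 2 to maintain their merged hull $Q_i$. It keeps two invariants.

- **(I1)** No point of $B_i$ lies in the $x$-range of an arc of $O_{i+1}$.
- **(I2)** No apex on $Q_i$ is adjacent to a vertex of $Y_i$.

By (I2), the neighbors of any apex on $Q_i$ are the endpoints of its arc. So $Q_i$ is the outline of a list $M_i$ consisting of single edges and arcs of $O_{i+1}$.

Each link of $O_i$ is a **group** of one to four consecutive links of $M_i$, called its members. To **pack** a run of links is to divide it into groups of four, with the last group possibly smaller. Every link of $M_i$ points to its group.

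Finally, the layer keeps an $x$-sorted list $X_i$. It contains the points of $B_i$ at the layer's creation, all points inserted since then, and all joints that $O_{i+1}$ has had since then. Nothing leaves $X_i$ during a life.

**Opening an arc.** A **key** identifies one edge of an arc. There are three kinds.

1. A *position key* is an $x$-coordinate. It identifies the edge whose $x$-range contains it.
2. A *removal key* identifies the edge entering or leaving a vertex that is about to be removed.
3. A *tangent key* is a point $p$ outside the arc's $x$-range that lies above exactly one of its two end lines. The heights of the successive edge lines at $x(p)$ are monotone, so the side on which $p$ lies changes exactly once. The key identifies the first edge after that change. This edge starts at a vertex $w$ such that the line $pw$ supports the hull.

In each case, the member of a group that contains the key edge can be found in constant time.

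When layer $i$ **splits** an arc of its input, it calls $\mathrm{Open}_{i+1}$ on that arc and adds the new joints to $X_i$. If the arc's apex is already in $P_i$, it replaces the apex using the outline of the returned list.

For an arc $g$ of $O_i$, the procedure $\mathrm{Open}_i(g,\text{key})$ is as follows.

1. Find the member of $g$ containing the key edge.
2. If this member is an arc, split it with the same key and substitute the result into $M_i$.
3. Make the key edge a group by itself. Pack the remaining links of $g$ on its left, and separately those on its right. Substitute these groups for $g$ in $O_i$, and return them.

**Restoring the invariants.** To **clean** a list of input links, layer $i$ looks for an arc whose endpoints are not consecutive in $X_i$. It splits that arc at the position of the element following the left endpoint. It repeats this until no such arc remains in the list.

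To **settle**, the layer looks for an apex on $Q_i$ adjacent to a vertex $p$ of $Y_i$, and splits its arc with tangent key $p$. It repeats this until (I2) holds, inspecting only new adjacencies on $Q_i$.

The tangent key is valid. By (I1), $p$ is outside the arc's $x$-range. The line from $p$ to the apex supports $P_i$, so its slope lies between the slopes of the two end edges. Hence $p$ is above exactly one end line.

**Creating a layer.** Form $X_i$ by merging $B_i$ with the joints of $O_{i+1}$. Clean $O_{i+1}$, initialize Theorem 2 on $P_i$ and $Y_i$, and settle. Then pack all of $M_i$ to obtain $O_i$.

**Removing a point.** A point $r\in B_j$ is removed only when it is a vertex of $Q_j$.

1. Follow group pointers from layer $j$ toward younger layers, checking membership in each merged hull. This finds the least $f$ for which $r$ is a vertex of $H_f$.
2. For $i=f,\dots,j$, make each of the two edges of $H_i$ at $r$ a link of $O_i$. Where necessary, layer $i-1$ splits an arc with a removal key. For $i=0$, call $\mathrm{Open}_0$ directly.
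3. Delete $r$ from $B_j$, apply the resulting replacement to $Y_j$, and settle. Pack the new links of $M_j$, and substitute them for the two edges at $r$ in $O_j$.
4. For $i=j-1,\dots,\max(f-1,0)$, take the new links of $O_{i+1}$, add their joints to $X_i$, and clean them. Replace $r$ in $P_i$ using their outline. If $i\ge f$, settle, pack, and substitute as in step 3.

**Insertions and deletions.** To insert a point, add it to $X_0,X_1,\dots,X_{T-1}$ in that order, and tick. To delete a point, mark it and put it in a queue. We also enqueue a marked point of $B_i$ whenever it appears on $Q_i$.

Before an update ends, we empty the queue. If a dequeued point is still present and is a vertex of its own layer's merged hull, we remove it and tick. Otherwise we discard the queue entry.

## 4 Proof of Theorems 2 and 3

We address the three obstacles in order, beginning with the hidden-vertex problem.

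For Theorem 2, we run (T1) on $Y$ and an auxiliary chain $D$, initially equal to $P$. Between operations we maintain

$$
D\text{ covers }P,\qquad\text{and the upper hull of }D\cup Y\text{ is }Q. \tag{1}
$$

Inside (T1), we lift $Y$ infinitesimally, so that it wins ties with $D$.

Suppose a vertex of $Q$ is being replaced. Write $a$ and $b$ for its left and right neighbors on $Q$, and $J$ for its cone in $Q$. Only the stretch between $a$ and $b$ changes, and every new edge has slope in $J$. The next lemma lets $D$ catch up with any new edges that we already know.

**Lemma 4.** *Suppose we are given, in order, $k$ edges of the new stretch, and the merger holds the current $Y$. Using only replacements permitted by (T1), we can cut $D$ down to its part on or below the lines of these edges. This creates at most $2k$ vertices. Apart from the merger's time, the cost is $O(k+1)$ plus a constant for each vertex entering or leaving the merger's hull during the current operation.*

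*Proof.* Let $\ell$ be one of the lines. Both $P$ and $Y$ lie on or below it. If $D$ has a vertex above $\ell$, choose a vertex $z$ of $D$ extreme for the slope of $\ell$. Since $Y$ lies on or below $\ell$, the vertex $z$ is on the merger's hull and may be replaced.

Replace $z$ by the points where $\ell$ crosses its incident edges, including a crossing only if the other endpoint is strictly below $\ell$. This preserves the part of $D$ on or below $\ell$. Repeating the step completes the cut and creates at most two vertices.

To find the successive vertices $z$, move a pointer rightward from $a$ along the merger's hull, taking the lines in decreasing order of slope. After a replacement, resume at the replaced vertex's left neighbor. Each replacement adds $O(1)$ repeated steps. Every other vertex visited is $a$, $b$, the original vertex between them, or a vertex that appeared during this operation. ∎

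*Proof of Theorem 2.* Store $P$ in a finger tree. There are three cases.

**A vertex of $P$ that is not on $Q$.** Update the finger tree. The hull $Q$ is unchanged, and (1) continues to hold.

**A vertex $r$ of $P$ that is on $Q$.** Let $L$ replace $r$, and let $P^+$ consist of $L$ and the two neighbors of $r$ in $P$. For slopes in $J$, the new extreme vertex of $P$ lies in $P^+$.

We first follow the new stretch from $a$ until we meet a vertex $w_a$ of $P$. If $a\in P$, set $w_a=a$. Otherwise, suppose we have reached $y\in Y$. Find the vertex $w\in P^+$ to the right of $y$ that maximizes the slope of $yw$. The next vertex of $Q$ is either $w$ or the successor of $y$ in $Y$, whichever gives the larger slope. A missing candidate is ignored.

Since $y$ lies above $P$, the slopes from $y$ to the vertices on its right first increase and then decrease. As we advance along $Q$, the maximizer $w$ moves only rightward. One scan of $P^+$ therefore suffices for the entire walk. Every vertex reached, except possibly $b$, is new on $Q$.

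If this walk reaches $b$, we know the entire stretch. Otherwise, walk symmetrically from $b$ to a vertex $w_b\in P$. Apply Lemma 4 to all edges found. If they make up the entire stretch, (1) is restored.

In the remaining case, $w_a$ is strictly left of $w_b$. If $a\in Y$, let $\ell_a$ be the line of the edge by which we reached $w_a$. If $a\in P$, let it be the line $ar$. Define $\ell_b$ symmetrically.

Both lines support the trimmed $D$: they have $D$ on or below them, and they contain $w_a$ and $w_b$, respectively. Moreover, $D$ has no edge with slope strictly between their slopes. Before trimming, $r$ was extreme in $D$ throughout $J$, and no trimming line has a slope in this open interval.

It follows that $z=\ell_a\cap\ell_b$ is a vertex of $D$, and that the segments $w_az$ and $zw_b$ lie on $D$. Since $Y$ lies on or below both lines, $z$ is also a vertex of the merger's hull.

Replace $z$ by the vertices of $P$ from $w_a$ to $w_b$, omitting either endpoint if it is already a vertex of $D$. If $z$ is itself a vertex of $P$, the chains already agree there and no replacement is needed.

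Now $D$ covers $P$ and agrees with it for all slopes between those of $\ell_a$ and $\ell_b$. For the other slopes in $J$, trimming has made the merged hull correct. Thus (1) holds. The merger reports the remaining new vertices of $Q$, including any newly exposed vertices of $Y$.

**A vertex $p$ of $Y$ that is on $Q$.** Let $L$ replace $p$, and let $Y^+$ consist of $L$ and the neighbors of $p$ in $Y$. The cones of the vertices of $Y^+$ divide $J$ into intervals $J_y$.

Locate the ends of $J$ among the edge slopes of $P$ in $O(\log m)$ time. Locate the intermediate boundaries by successive finger searches. For each $y\in Y^+$, this identifies the subchain of $P$ that is extreme on $J_y$.

Compute the tangents from $y$ to this subchain by binary search. They determine the interval, possibly empty, within $J_y$ on which $y$ is extreme in $Q$. On the rest of $J_y$, the extreme vertex belongs to $P$. We can now list the new stretch in time proportional to its length plus $|Y^+|$. Perform the replacement of $p$ in the merger, and apply Lemma 4 to the whole stretch. This restores (1).

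**Total cost.** For $y\in Y$, let $\mu_y$ count the edges of $P$ with slope in the cone of $y$, assigning boundary slopes to one side. The searches in the third case cost

$$
O\Bigl(\log m+|L|+\sum_{y\in L}\log(1+\mu_y)\Bigr).
$$

Let $\Psi=\sum_{y\in Y}\log_2(1+\mu_y)$, so that $0\le\Psi\le m$. A replacement in $P$ destroys two edges and lowers $\Psi$ by at most two. A replacement in $Y$ raises $\Psi$ by at least

$$
\sum_{y\in L}\log_2(1+\mu_y)-\log_2(1+m),
$$

because the cones of surviving vertices only grow. Hence all these searches cost $O(m+d\log m)$.

Every vertex enters $Q$ at most once, so $O(m)$ trimming lines are used and $D$ has $O(m)$ vertices over time. Each of these enters the merger's hull at most once. All remaining work, and the space, are therefore $O(m)$. ∎

We next show that the layers describe the true hulls. This is where (I1) rules out points in slivers.

**Lemma 5.** *The procedures of Section 3 maintain (I1) and (I2), and $M_i$ and $O_i$ describe $H_i$. During a life of layer $i$, a joint of $O_i$ remains a joint until it is removed, and a single-edge link remains a link until one of its endpoints is removed.*

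*Proof.* Suppose the invariants hold and $O_{i+1}$ describes $H_{i+1}$. Then $Q_i$ covers $H_i$. A single edge of $M_i$ joins two points of the set defining $H_i$ and supports $Q_i$, so it is an edge of $H_i$.

Now consider an arc of $M_i$. Its two end lines support $Q_i$. By (I1), every point of $B_i$ lies to its left or to its right. A point on the left lies below the first edge line, and hence below all its edge lines. The same holds on the right, using the last edge line. So the entire arc belongs to $H_i$. This proves that $M_i$, and therefore $O_i$, describes $H_i$.

Cleaning establishes (I1), since $B_i\subseteq X_i$, and further splits preserve it. Settling establishes (I2). Both loops terminate because every split adds a joint.

When $\mathrm{Open}_i$ splits a member of a group, all the resulting edge lines support $H_i$. No vertex of $Y_i$ is exposed, and the outline of the returned list simply takes the member's place. Thus the invariants are preserved.

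Every other split by layer $i$ concerns an arc outside $M_i$, and leaves existing groups intact. This is immediate for cleaning and settling. For step 2 of a removal, first consider layer $f-1$. It has no link containing $r$, since $r\notin H_{f-1}$. For a layer $i\ge f$, the preceding iteration has already made both links of $M_i$ at $r$ single edges. Any input arc still incident to $r$ is therefore outside $M_i$.

After step 2, the neighbors of $r$ on each affected $Q_i$ are joints. Replacing $r$ and settling change only the stretch between those joints, as steps 3 and 4 require.

Finally, after its creation, $O_i$ changes only by subdividing an arc or replacing the two edges at a removed vertex. This proves the last statement. ∎

Cleaning requires the position of each new joint in $X_i$. We cannot afford a fresh search for it.

**Lemma 6.** *Over one life of layer $i\ge1$, positions can be transferred between $X_i$ and $X_{i-1}$ in total time linear in the final length of $X_i$.*

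*Proof.* We have $X_{i-1}\subseteq X_i$. Indeed, the points of $B_{i-1}$ and all later insertions arrived during the life of layer $i$. Every joint of $O_i$ is a point of $B_i$ or a joint of $O_{i+1}$.

Flag the elements of $X_i$ that belong to $X_{i-1}$, and keep pointers between the two copies. Store each **gap** of unflagged elements in a finger tree. We rebuild the gaps whenever layer $i-1$ is created, which happens at most twice during the life. Otherwise, there are three operations.

- A new joint of $O_i$ must be added to $X_{i-1}$. Split its gap at that joint. The nearer end of the gap gives a flagged neighbor, and hence the required position.
- A newly inserted point, already placed in $X_{i-1}$, must be added to $X_i$. Its neighbors identify a gap, which we search and split.
- A new joint of $O_{i+1}$ is added to $X_i$ at a known position. This is an insertion into a gap.

Give a gap of size $g$ potential $g-\log_2(1+g)\ge0$. An insertion raises the potential by at most one. A split into sizes $g_1,g_2$ lowers it by at least $\log_2(1+\min(g_1,g_2))$. The bound follows from (T3). ∎

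It remains to address the blow-up problem. The following count includes requests from all younger layers together.

**Lemma 7.** *During one life of layer $i$, there are at most $5\cdot2^i$ calls to $\mathrm{Open}_i$.*

*Proof.* Each call turns an edge of $H_i$ into a link of $O_i$. By Lemma 5, different calls have different key edges.

Call a point *recent* if it is inserted or removed during this life. There are at most $2^i$ recent points. Each removal destroys at most two edges of $H_i$, so at most $2\cdot2^i$ key edges are destroyed. This includes all edges identified by removal keys.

Consider a key edge that survives to the end of the life. Its request originated in some layer $i'<i$.

If it came from a position key, the key was an element of $X_{i'}$ strictly inside an arc's $x$-range. Such an element is a point of the batch of layer $i'$, a later insertion, or a former joint that has been removed. In every case it is recent. The final hull has at most one edge spanning the $x$-coordinate of each recent point. This accounts for at most $2^i$ edges.

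If it came from a tangent key $p$, then $p\in B_{i'}$ is recent. The edge starts at a vertex $w$ for which the line $pw$ supported $H_{i'+1}$, and hence also $H_i$. Since $H_i$ only shrinks and $w$ survives, this line still supports the final hull. Each recent point has at most two tangent vertices there. This accounts for at most $2\cdot2^i$ edges. ∎

**Lemma 8.** *During one life of layer $i$, at most $35\cdot2^i$ distinct points are joints of $O_i$.*

*Proof.* Use downward induction on $i$. The list $O_T$ has two joints.

Every joint of $M_i$ is a joint of $O_{i+1}$ or a point of $B_i$. A life of layer $i$ is contained in a life of layer $i+1$, so there are at most $35\cdot2^{i+1}+2^i$ such joints.

Packing a run turns at most a quarter of its interior joints into joints of $O_i$. At creation and after a removal, all those interior joints are new to $M_i$.

During an opening, suppose $\nu$ joints are new to $M_i$. The group had at most three interior joints before. The number added to $O_i$ is therefore at most

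$$
2+\frac{3+\nu}{4}\le3+\frac{\nu}{4}.
$$

Including the sentinels and applying Lemma 7, the total is at most

$$
2+\frac{35\cdot2^{i+1}+2^i}{4}+15\cdot2^i\le35\cdot2^i. \qquad ∎
$$

We can now prove the main theorem.

**Theorem 3 (restated).** *There is a deterministic data structure that explicitly maintains the convex hull of $n$ points in the plane, using $O(n)$ space and $O(\log n)$ amortized time per insertion or deletion.*

*Proof.* **Correctness.** A vertex of $H_0$ belonging to $B_j$ is also a vertex of $H_j$. It is a vertex of $Q_j$, because the arcs of $M_j$ contain only older points. Once the queue is empty, no such vertex is marked. Hence $H_0$ is the hull of the undeleted points and the sentinels.

Associate an immutable tree node with every link. A single edge is a leaf. A group with several members has their nodes as children, and a group with one member reuses that member's node. Each node's data is computed in constant time when its link is created.

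Each layer adds at most one to the height. By Lemma 8, $O_0$ has $O(1)$ links, which we place under a root. After each update, we discard the two sentinel edges by copying the two outer paths and contracting unary nodes. This takes $O(T)$ time and gives the tree of Definition 1, with height at most $T+1$.

**Cost.** Consider a life of layer $i$ in which $d$ points are removed from $B_i$. By Lemma 8, its input and output have $O(2^i)$ joints over time. An opening or a removal creates one more link than it creates joints, so they also have $O(2^i)$ links over time.

Consequently, $X_i$ has length $O(2^i)$, and $O(2^i)$ vertices ever belong to $P_i$ or $Y_i$. Theorem 2 bounds the merging time by $O(2^i+dT)$. Lemma 6 bounds the work on the sorted lists by $O(2^i)$; the list $X_0$ has constant length and is scanned directly.

Creation, cleaning, settling, packing, and queueing take constant additional time per vertex, link, or opening. Here we charge each recursive opening to the layer that serves it. Tracing a removed point takes constant time per layer. Forming the batch and deleting from it cost $O(2^i)$ amortized time by (T2).

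Thus a life costs $O(2^i+dT)$. Layer $i$ has at most $2^{T-i}$ lives, and each removal belongs to exactly one batch. Summing over all layers gives $O(T2^T)$ time. The space at any moment is $\sum_i O(2^i)=O(2^T)$.

**Global rebuilding.** Start a phase with $n_0$ points by inserting them into a fresh structure. End it after $\lfloor n_0/2\rfloor+1$ further updates. Each update accounts for at most one tick, so we may take $2^T=\Theta(n_0+1)$. The current number of points stays within a constant factor of $n_0$, up to an additive constant. Charging each rebuild to the preceding phase gives the stated bounds. ∎

**Corollary 9.** *With deterministic $O(\log n)$ amortized updates and linear space, a planar convex hull supports the following operations in worst-case time:*

- *its area, perimeter, and number of vertices in $O(1)$ time;*
- *extreme-point, tangent, containment, and line-intersection queries in $O(\log n)$ time;*
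- *the area on one side of a query line, and the $k$-th vertex, in $O(\log n)$ time;*
- *reporting $k$ consecutive vertices in $O(\log n+k)$ time.*

*Proof.* Weight each edge by its signed trapezoid area, its length, and the number one. The perimeter requires a square-root operation to compute lengths. The three totals are read from the roots.

The searches are the usual binary searches on a convex chain [14], guided by the first and last edges stored at each node. The total weight between two edges is obtained from $O(\log n)$ nodes, which gives the area cut off by a line. Stored counts locate the $k$-th vertex. Since every internal node branches, an in-order traversal gives the reporting bound. ∎

**Corollary 10.** *A sequence of $N$ updates can be processed online in $O(N\log N)$ time and space so that every past hull remains available for all queries of Corollary 9, with the same query bounds.*

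*Proof.* Tree nodes are immutable, and their number is bounded by the running time. Retain them, together with the roots after each update. ∎
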